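\documentclass[12pt]{amsart}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sel}{\mathcal{S}}
\newcommand{\dd}{\mathrm{d}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}

\numberwithin{equation}{section}

\begin{document}
\title[The prime number theorem in the Selberg class]{Failure of the prime number theorem in the Selberg class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct entire functions in the Selberg class that vanish at $s=1$, which disproves the conjecture that no member of the class has a zero on the line $\Re e\: s=1$. The examples exist in every degree $d\geq 30$ and have Euler products of Hecke type that satisfy the Ramanujan bound. It follows that the prime number theorem does not hold throughout the Selberg class, even among functions with non-negative von Mangoldt coefficients.
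\end{abstract}

\maketitle

\section{Introduction}

The analytic core of the prime number theorem is the fact that $\zeta(s)$ has no zeros on the line $\Re e\: s=1$. The same property has been verified for many other $L$-functions, notably for the standard $L$-functions of $GL(n)$ by Jacquet and Shalika \cite{JS} and for Rankin-Selberg $L$-functions by Shahidi \cite{Shahidi}. These proofs rely on the arithmetic or automorphic origin of the functions. A basic problem in the axiomatic theory initiated by Selberg \cite{Selberg} asks whether the Euler product and the functional equation already suffice. Accounts of that theory can be found in \cite{Kaczorowski,KPsurvey,Perelli}.

We write $s=\sigma+it$. The \emph{Selberg class} $\Sel$ consists of the Dirichlet series $F(s)=\sum_{n=1}^{\infty}a(n)n^{-s}$, absolutely convergent for $\sigma>1$, that have the following properties:
\begin{itemize}
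\item[(S.1)] $(s-1)^{m}F(s)$ is entire of finite order for some integer $m\geq 0$;
\item[(S.2)] there are $Q>0$, $\lambda_j>0$, $\Re e\:\mu_j\geq0$, and $|\omega|=1$ such that, with
\begin{equation}\label{eq gamma}
\gamma(s)=Q^{s}\prod_{j=1}^{r}\Gamma(\lambda_j s+\mu_j),
\end{equation}
the function $\Xi=\gamma F$ satisfies $\Xi(s)=\omega\,\overline{\Xi(1-\bar{s})}$;
\item[(S.3)] $a(n)\ll_{\varepsilon} n^{\varepsilon}$ for every $\varepsilon>0$;
\item[(S.4)] $\log F(s)=\sum_{n} b(n)n^{-s}$ for $\sigma>1$, where $b$ is supported on the prime powers and $b(n)\ll n^{\vartheta}$ for some $\vartheta<1/2$.
\end{itemize}
The \emph{degree} of $F$ is $d=2\sum_{j}\lambda_j$. Let $m_F$ be the least admissible $m$ in (S.1), and put $\Lambda_F(n)=b(n)\log n$. The \emph{prime number theorem} for $F$ is the relation
\begin{equation}\label{eq PNT}
\psi_F(x)=\sum_{n\leq x}\Lambda_F(n)=m_F\,x+o(x)\qquad\mbox{as }x\to\infty.
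\end{equation}
Although the axioms provide no positivity, Kaczorowski and Perelli were able to extend the classical equivalence to the whole class.

\begin{theorem}[\cite{KPpnt}]\label{th KP}
A function $F\in\Sel$ satisfies \eqref{eq PNT} if and only if $F(1+it)\neq0$ for all $t\in\R$.
\end{theorem}

Both statements have been conjectured to hold for every $F\in\Sel$. They follow from Selberg's orthonormality conjecture \cite{CG,Murty}, and also from a weaker hypothesis introduced in \cite{KPpnt}. They are true when $d<2$, because the members of $\Sel$ of such degrees have been classified \cite{CG,KP1,KP7}. To our knowledge, the general case has remained open.

We show here that the conjecture is false. It already fails for Euler products shaped like those of holomorphic newforms.

\begin{theorem}[A zero at $s=1$]\label{th main}
Let $\lambda_1,\dots,\lambda_r$ and $\mu_1,\dots,\mu_r$ be positive real numbers with $d=2\sum_j\lambda_j\geq30$, let $\omega\in\{-1,1\}$, and let $N>0$. For every sufficiently large $Q$ there are real numbers $a(p)$ with
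\begin{equation}\label{eq ap}
|a(p)+1|\leq(1+\log p)^{-N}\qquad\mbox{for all primes }p
\end{equation}
such that
\begin{equation}\label{eq Euler}
F(s)=\prod_{p}\left(1-a(p)p^{-s}+p^{-2s}\right)^{-1}
\end{equation}
extends to an entire function of finite order and, with $\gamma$ as in \eqref{eq gamma},
\begin{equation}\label{eq FE}
\gamma(s)F(s)=\omega\,\gamma(1-s)F(1-s).
\end{equation}
This function belongs to $\Sel$. It has a simple zero at $s=1$ and no other zero on $\Re e\: s=1$.
\end{theorem}

By \eqref{eq ap} we have $|a(p)|<2$, so the local roots in \eqref{eq Euler} have modulus one. The functional equation can be of an entirely classical kind. For instance, the choice $r=30$, $\lambda_j=\mu_j=1/2$, and $Q=(q/\pi^{30})^{1/2}$ gives the gamma factor of a product of thirty odd Dirichlet $L$-functions, with any large integer $q$ as conductor. The position of the zero is not special either.

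\begin{corollary}[Prescribed boundary zeros]\label{cor zeros}
Let $\tau_1,\dots,\tau_k$ be real numbers, not necessarily distinct. There is an entire function $F\in\Sel$ whose zeros on $\Re e\: s=1$, counted with multiplicity, are precisely $1+i\tau_1,\dots,1+i\tau_k$, and for which
\begin{equation}\label{eq psi}
\psi_F(x)=-\sum_{j=1}^{k}\frac{x^{1+i\tau_j}}{1+i\tau_j}+o(x)\qquad\mbox{as }x\to\infty.
\end{equation}
\end{corollary}

Each of the two main axioms is known to be flexible in the absence of the other. Hecke \cite{Hecke} found functional equations with infinite-dimensional spaces of Dirichlet series solutions, and a related abundance of Fourier summation formulas on sufficiently dense sets of nodes appears in the work of Kulikov, Nazarov, and Sodin \cite{KNS}. Euler products with prescribed zeros can be obtained by discretizing a continuous distribution of primes. This was done for Beurling zeta functions in \cite{DMV} and, by means of primes in short intervals, for Helson zeta functions in \cite{BR,Seip}. We borrow this discretization idea.

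A zero on the boundary line brings a difficulty of its own. It forces $a(p)$ to have size one on average, so that the contribution of the composite integers cannot be estimated by taking absolute values. We therefore perturb $1/\zeta$ and use the cancellation of the M\"obius function in short intervals. Our main estimate says that, once the smooth part of the perturbation has been factored out, its effect on short sums of coefficients is of second order. This leaves enough room to divide by $1/\zeta$ and to solve \eqref{eq FE} by iteration.

The paper is organized as follows. In Section \ref{section application} we deduce Corollary \ref{cor zeros} from Theorem \ref{th main} and give a counterexample to \eqref{eq PNT} with $\Lambda_F\geq0$. Section \ref{section short} contains the short interval estimate, and Theorem \ref{th main} is proved in Section \ref{section proof}. In Section \ref{section remarks} we comment on the limits of the result. We show there, in particular, that the one-sided bound $\Re e\: a(p)\geq-1$ rules out a zero at $s=1$.

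\section{Application: The prime number theorem}\label{section application}

In this section $F_0$ denotes one of the functions supplied by Theorem \ref{th main}, and we write its prime coefficients as $a(p)=2\cos\theta_p$. Then $\Lambda_{F_0}(p^k)=2\cos(k\theta_p)\log p$. The class $\Sel$ is closed under multiplication and contains all vertical shifts of its entire members.

\begin{proof}[Proof of Corollary \ref{cor zeros}]
The function $F(s)=\prod_{j=1}^kF_0(s-i\tau_j)$ lies in $\Sel$ and has the required zeros. By \eqref{eq ap} and Chebyshev's bound, $\sum_{n\leq x}|\Lambda_{F_0}(n)+\Lambda(n)|=o(x)$. Hence
\[
\psi_F(x)=-\sum_{j=1}^{k}\sum_{n\leq x}\Lambda(n)n^{i\tau_j}+o(x),
\]
and \eqref{eq psi} follows from the ordinary prime number theorem by partial summation.
\end{proof}

One might hope to rescue \eqref{eq PNT} by assuming that $\psi_F$ is non-decreasing, as in the classical Tauberian setting. This is not enough.

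\begin{theorem}\label{th positive}
For each real $\tau\neq0$ there is $F\in\Sel$ with $\Lambda_F\geq0$ and $m_F=4$ such that
\[
\psi_F(x)=4x-2\,\Re e\:\frac{x^{1+i\tau}}{1+i\tau}+o(x).
\]
In particular, $\psi_F(x)/x$ has no limit.
\end{theorem}
\begin{proof}
Take $F(s)=\zeta(s)^4F_0(s+i\tau)F_0(s-i\tau)$. Since $F_0(1\pm i\tau)\neq0$, the pole at $s=1$ has order four. Moreover,
\[
\Lambda_F(p^k)=4\left(1+\cos(k\theta_p)\cos(k\tau\log p)\right)\log p\geq0.
\]
The asymptotic formula is a consequence of \eqref{eq psi} and the ordinary prime number theorem.
\end{proof}

\section{Perturbations of $1/\zeta$ in short intervals}\label{section short}

It is convenient to treat Dirichlet series and integrals together. For a locally finite complex measure $\nu$ on $\R$ we set
\[
\widehat{\nu}(s)=\int_{\R}e^{(1-s)u}\,\dd\nu(u)
\]
wherever the integral converges absolutely, and we identify a function $f$ with the measure $f(u)\dd u$. The series $\sum_n c(n)n^{-s}$ is thus the transform of $\sum_n c(n)n^{-1}\delta_{\log n}$. In particular, for $\sigma>1$, the measures
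\[
Z=\sum_{n=1}^{\infty}\frac{1}{n}\,\delta_{\log n}\qquad\mbox{and}\qquad W=\sum_{n=1}^{\infty}\frac{\mu(n)}{n}\,\delta_{\log n}
\]
have transforms $\zeta$ and $1/\zeta$. We write $\|\nu\|$ for the total variation of $\nu$, and $\exp^{*}(\nu)=\sum_{k\geq0}\nu^{*k}/k!$.

Fix a number $K\geq8$. For measures $\nu$ and Borel functions $f$ that vanish on $(-\infty,0)$, put
\[
\|\nu\|_K=\sup_{u\geq0}\,(1+u)^{K}|\nu|([u,u+1]),\qquad |f|_K=\sup_{u\geq0}\,(1+u)^{K}|f(u)|.
\]
Then $\|f\|_K\leq|f|_K$ and $\|\nu\|\ll\|\nu\|_K$. If $u_1+u_2\geq u$, one of the two summands is at least $u/2$. This gives
\begin{equation}\label{eq algebra}
\|\nu_1*\nu_2\|_K\ll\|\nu_1\|_K\|\nu_2\|_K,\qquad |\nu*f|_K\ll\|\nu\|_K|f|_K.
\end{equation}

Let $U=60\log n_0$, where $n_0$ is a large integer. The points $12\log k$, $k\in\mathbb{N}$, divide $[U,\infty)$ into intervals, closed on the left and open on the right, which we call \emph{long cells}. In the same way, the points $\frac52\log k$ divide $[U,\infty)$ into \emph{short cells}. A long cell $I$ or a short cell $J$ with left endpoint $u$ satisfies, respectively,
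\[
e^{-u/12}\leq|I|\ll e^{-u/12},\qquad e^{-2u/5}\leq|J|\ll e^{-2u/5}.
\]
Implied constants in this section may depend on $K$. They do not depend on $U$ unless this is indicated by a subscript, and $U$ is always assumed to be sufficiently large.

The arithmetic input is the following theorem. Its first part is due to Huxley \cite{Huxley} and its second part to Ramachandra \cite{Ramachandra}; see also \cite{Motohashi}.

\begin{theorem}\label{th short}
Fix $\theta\in(7/12,1)$ and $B>0$. As $x\to\infty$, uniformly for $x^{\theta}\leq h\leq x$,
\[
\pi(x+h)-\pi(x)\sim\frac{h}{\log x}\qquad\mbox{and}\qquad\sum_{x<n\leq x+h}\mu(n)\ll_{\theta,B}\frac{h}{(\log x)^{B}}.
\]
\end{theorem}

We apply it with some $\theta<3/5$. For a short cell $J$ with left endpoint $u$ it yields
\begin{equation}\label{eq primes}
\sum_{\log p\in J}\frac1p\gg\frac{|J|}{u}.
\end{equation}
It also shows that, for $y\geq U/4$ and $e^{-2y/5}\leq\ell\leq1/4$,
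\begin{equation}\label{eq Moebius}
|W(I')|\ll\ell\,y^{-2K}\qquad\mbox{for every interval }I'\subseteq[y,y+\ell].
\end{equation}
Indeed, let $x=e^y$ and $h=x(e^{\ell}-1)$. Up to $O(1)$, the sum of $\mu(n)$ over any subinterval of $[x,x+h]$ is the difference of two sums over intervals that end at $x+2h$ and have length between $h$ and $2h$. Partial summation then inserts the weight $1/n$.

We now describe the perturbation. Let $L$ be a complex-valued Borel function with
\begin{equation}\label{eq L}
L(u)=0\quad\mbox{for }u<U,\qquad|L|_K\leq1.
\end{equation}
All estimates below are uniform in $L$. Put $\varepsilon_p=0$ if $\log p<U$. If $\log p$ lies in the short cell $J$, put
\[
\varepsilon_p=\Bigg(\sum_{\log q\in J}\frac1q\Bigg)^{-1}\int_JL(u)\,\dd u,
\]
where $q$ runs over primes. By \eqref{eq primes},
\begin{equation}\label{eq epsilon}
\alpha_p:=(1+\log p)^{K-2}|\varepsilon_p|\ll\frac{1}{\log p},\qquad\mbox{and hence}\qquad|\varepsilon_p|\leq\alpha_p\leq\frac1{10}.
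\end{equation}
The discretization error is the measure
\[
P=\sum_p\frac{\varepsilon_p}{p}\,\delta_{\log p}-L(u)\,\dd u.
\]
For every short cell $J$ we have
\begin{equation}\label{eq P}
P(J)=0,\qquad|P|(J)\leq2\int_J|L(u)|\,\dd u.
\end{equation}
Thus $\|P\|_K\ll1$, and \eqref{eq algebra} gives $\|\exp^*(\pm P)\|_K\ll1$.

Let $F$ be the Euler product \eqref{eq Euler} with $a(p)=-1+\varepsilon_p$. To account for the higher prime powers, consider
\[
H_p(z)=\frac{e^{-\varepsilon_pz}}{(1-z)(1+z+z^2-\varepsilon_pz)}=1+O(z^2).
\]
For $|z|\leq4/5$ we have $|1+z+z^2|=|1-z^3|/|1-z|\geq1/4$. Therefore $H_p$ and $1/H_p$ are holomorphic and uniformly bounded on this disc, and their $k$-th Taylor coefficients are $O((5/4)^k)$. As $2^{-3/5}<4/5$, the sums of the absolute values of the terms of the Dirichlet series $\prod_pH_p(p^{-s})^{\pm1}$ at $s=3/5$ are at most $\prod_p(1+O(p^{-6/5}))$. These series are hence the transforms of measures $\eta^{\pm}$ on $[0,\infty)$ with
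\begin{equation}\label{eq eta}
\int e^{2u/5}\,\dd|\eta^{\pm}|(u)\ll1.
\end{equation}
Comparing Euler factors, we find for $\sigma>1$ that
\begin{equation}\label{eq zetaF}
\zeta(s)F(s)=\widehat{\eta^{+}}(s)\exp\Big(\sum_p\varepsilon_pp^{-s}\Big).
\end{equation}
Equivalently,
\begin{equation}\label{eq factorization}
F(s)=\widehat{M}(s)\,e^{\widehat{L}(s)},\qquad\mbox{where}\quad M=W*\eta^{+}*\exp^{*}(P).
\end{equation}

The whole construction rests on the next lemma. Its point is that the exponent involves $2K$, although $L$ only decays like $u^{-K}$.

\begin{lemma}\label{main lemma}
Let $I$ be a long cell with left endpoint $u$. For every interval $I'\subseteq I$,
\[
|M(I')|\ll|I|\,u^{5-2K}.
\]
\end{lemma}
\begin{proof}
Write $W=W_1+W_2$ and $\eta^{+}=\eta_1+\eta_2$, where $W_1$ and $\eta_1$ are the restrictions to $[0,u/4]$. Write also $P=P_1+P_2$, where $P_1$ is the restriction of $P$ to the union of the short cells with left endpoint at most $u/4$. With $T=\exp^*(P)$ and $T_1=\exp^*(P_1)$,
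\begin{equation}\label{eq four}
M=W_2*\eta^{+}*T+W_1*\eta_2*T+W_1*\eta_1*(T-T_1)+W_1*\eta_1*T_1.
\end{equation}
We estimate the four terms on $I'$, using that $\|W_1\|\ll u$ and $\|\eta^+\|+\|T\|\ll1$.

Since $|I|\geq e^{-u/10}$, the bound \eqref{eq Moebius} applies with $\ell=|I|$ and any $y\geq u/4$. So $W_2$ assigns mass $O(|I|u^{-2K})$ to every translate of $I'$, and the first term contributes $O(|I|u^{-2K})$.

By \eqref{eq eta}, $\|\eta_2\|\ll e^{-u/10}$. The second term thus contributes $O(ue^{-u/10})$, which is $O(|I|ue^{-u/60})$.

For the third term, note that
\[
T-T_1=P_2*T_1*\sum_{k\geq1}\frac{P_2^{*(k-1)}}{k!}
\]
is the convolution of $P_2$ with a measure of total variation $O(1)$. An interval meets at most two short cells that it does not contain. By \eqref{eq P}, the measure $P_2$ therefore assigns mass $O(e^{-u/10})$ to every interval. The contribution is again $O(|I|ue^{-u/60})$.

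In the fourth term, $W_1*\eta_1$ is supported in $[0,u/2]$ and has total variation $O(u)$. It thus remains to prove that
\begin{equation}\label{eq T1}
|T_1|(I'')\ll|I|\,u^{4-2K}
\end{equation}
for every interval $I''\subset[u/2,\infty)$ of length $|I|$. Suppose that $y_1,\dots,y_k$ lie in the support of $P_1$, hence in $[0,u/4+1]$, and that their sum $y$ is at least $u/2$. Then
\[
\prod_{i=1}^{k}(1+y_i)\geq\sum_{i<j}y_iy_j=\frac12\Big(y^2-\sum_{i=1}^ky_i^2\Big)\geq\frac y2\left(y-\frac u4-1\right)\gg u^2,
\]
uniformly in $k$. We raise this inequality to the power $K-2$ and insert it into each convolution power $|P_1|^{*k}$. Since $(1+y)^{K-2}\dd|P|(y)\leq\dd\alpha(y)+\dd\beta(y)$, where
\[
\alpha=\sum_p\frac{\alpha_p}{p}\,\delta_{\log p},\qquad\dd\beta(y)=\mathbf{1}_{[0,\infty)}(y)\frac{\dd y}{(1+y)^{2}},
\]
we obtain
\[
|T_1|(I'')\ll u^{4-2K}\exp^*(\alpha+\beta)(I'').
\]
The mass of $\exp^*(\alpha)$ at $\log n$ equals $n^{-1}\prod_{p^j\|n}\alpha_p^j/j!$, which is at most $1/n$ by \eqref{eq epsilon}. Hence
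\[
\exp^*(\alpha)(I'')\leq Z(I'')\ll|I|+e^{-u/2}\ll|I|.
\]
Also $\|\alpha\|\ll1$ by \eqref{eq epsilon}. Consequently, $\exp^*(\alpha+\beta)-\exp^*(\alpha)$ is the convolution of $\beta$ with a measure of total variation $O(1)$, and so it has a density bounded by $O(1)$. This proves \eqref{eq T1}.
\end{proof}

We can now remove the singularities of $\widehat M$ by subtracting a small density from $M$. Let $g$ vanish on $(-\infty,U)$. On each long cell $I$, let $g$ be the unique polynomial of degree at most $12$ such that
\begin{equation}\label{eq moments}
\int_Iy^jg(y)\,\dd y=\int_Iy^j\,\dd M(y),\qquad j=0,1,\dots,12.
\end{equation}

\begin{corollary}\label{cor g}
We have $g(u)\ll(1+u)^{5-2K}$ for $u\geq0$, and the variation of $g$ on $[0,u]$ is $O(e^{u/12})$. The function $D=\widehat{M}-\widehat{g}$ extends holomorphically to $\sigma>-1/50$, and
\begin{equation}\label{eq D}
D(s)\ll_U(1+|t|)^{25/2},\qquad-1/50<\sigma\leq2.
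\end{equation}
\end{corollary}
\begin{proof}
Let $I$ be a long cell with left endpoint $u$, and let $q_j(y)=((y-u)/|I|)^j$. On $I$, each $q_j$ is an average of indicator functions of subintervals. Lemma \ref{main lemma} thus gives $\int_Iq_j\,\dd M\ll|I|u^{5-2K}$. The matrix with entries $|I|^{-1}\int_Iq_iq_j\,\dd y$, $0\leq i,j\leq12$, is invertible and independent of $I$. So the coefficients of $g$ with respect to $q_0,\dots,q_{12}$ are $O(u^{5-2K})$, and the same bound holds for the supremum and the variation of $g$ on $I$. Only $O(e^{u/12})$ long cells meet $[0,u]$, and the first two assertions follow.

Put $\nu=M-g$. Since $|W|\leq Z$ and $\|\eta^+*\exp^*(P)\|\ll1$, we have $|\nu|([y,y+2])\ll1$ for all $y$. The restriction of $\nu$ to $[0,U)$ has an entire transform, which is $O_U(1)$ for $\sigma>-1/50$. On a long cell $I$ with left endpoint $u$, the measure $\nu$ annihilates the polynomials of degree at most $12$. Hence Taylor's formula gives, for $-1/50<\sigma\leq2$,
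\begin{align*}
\int_Ie^{(1-s)y}\,\dd\nu(y)&\ll|\nu|(I)\,e^{(1-\sigma)u}\min\left\{1,(|1-s||I|)^{13}\right\}\\
&\ll|\nu|(I)\,(1+|t|)^{25/2}\exp\left(\Big(\frac{51}{50}-\frac{25}{24}\Big)u\right).
\end{align*}
As $51/50<25/24$, the sum over all long cells converges locally uniformly and satisfies \eqref{eq D}.
\end{proof}

\section{Proof of Theorem \ref{th main}}\label{section proof}

We keep the notation of Section \ref{section short}, with $K=\max\{8,N+2\}$. From now on, implied constants may also depend on the $\lambda_j$ and $\mu_j$, but never on $Q$. Fix $0<\kappa\leq1/100$ such that $\mu_j>\kappa\lambda_j$ for all $j$. Then $\gamma$ has neither zeros nor poles in $\sigma\geq-\kappa$, and
\[
\chi(s)=\omega\,\frac{\gamma(1-s)}{\gamma(s)}
\]
is holomorphic on the strip $-\kappa\leq\sigma\leq1+\kappa$. Stirling's formula shows that on this strip
\begin{equation}\label{eq chi}
\chi(s)\ll Q^{1-2\sigma}(1+|t|)^{d(1/2-\sigma)}.
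\end{equation}
Every function of the form $A(s)+\chi(s)A(1-s)$ satisfies \eqref{eq FE}. We shall choose $L$ so that $F$ has this form. The second summand will be represented as the transform of an auxiliary unknown $\varphi$.

Let $X$ be the complex Banach space of pairs $(L,\varphi)$, where $L$ is a Borel function vanishing on $(-\infty,U)$ and $\varphi\in C^1(\R)$, for which
\[
\|(L,\varphi)\|_X=\max\Big\{|L|_K,\ \sup_{u\in\R}e^{\kappa|u|}|\varphi(u)|,\ \sup_{u\in\R}e^{\kappa|u|}|\varphi'(u)|\Big\}
\]
is finite. The first part of the proof is the construction of a map $(L,\varphi)\mapsto(L^{\sharp},\varphi^{\sharp})$ on the closed unit ball of $X$. Let $(L,\varphi)$ lie in this ball. Then \eqref{eq L} holds, so $P$, $\eta^{\pm}$, $M$, $g$, and $D$ are defined. Set $\varphi_{+}=\varphi\mathbf{1}_{[U,\infty)}$, $\varphi_-=\varphi-\varphi_+$, and $\rho=\mathbf{1}_{[U,U+1]}$. Define
\[
c=\int_U^{\infty}(g(u)-\varphi(u))\,\dd u,\qquad f=g-\varphi_{+}-c\rho,\qquad A=D+c\,\widehat{\rho}-\widehat{\varphi_{-}}.
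\]
These definitions are arranged so that $\int f(u)\,\dd u=0$ and
\begin{equation}\label{eq identity}
\widehat{M}(s)-\widehat{f}(s)=A(s)+\widehat{\varphi}(s),\qquad1<\sigma<1+\kappa.
\end{equation}
Corollary \ref{cor g} gives $c\ll U^{6-2K}$. It also shows that $A$ is holomorphic for $-1/50<\sigma<1+\kappa$, with
\begin{equation}\label{eq A}
A(s)\ll_U(1+|t|)^{25/2},\qquad-\kappa\leq\sigma\leq1+\kappa/2.
\end{equation}

We begin with the first component. Put
\[
R=(f*Z)*\eta^{-}*\exp^*(-P),\qquad L^{\sharp}=-\sum_{k=1}^{\infty}\frac{R^{*k}}{k}.
\]

\begin{claim}\label{claim L}
If $U$ is large enough, then $L^{\sharp}$ vanishes on $(-\infty,U)$, $|L^{\sharp}|_K\leq1/4$, and
\begin{equation}\label{eq Lsharp}
\widehat{M}(s)\,e^{\widehat{L^{\sharp}}(s)}=\widehat{M}(s)-\widehat{f}(s),\qquad\sigma>1.
\end{equation}
\end{claim}
\begin{proof}
The function $f$ vanishes on $(-\infty,U)$, and hence so do $f*Z$ and $R$. By Corollary \ref{cor g}, $f(u)\ll(1+u)^{6-2K}$, and the variation of $f$ on $[0,u]$ is $O(e^{u/12})$. Fix $u\geq U$ and write $f=f_1+f_2$, where $f_1=f\mathbf{1}_{[0,u/2]}$. Taking absolute values,
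\[
(f_2*Z)(u)=\sum_{n<e^{u/2}}\frac{f(u-\log n)}{n}\ll u^{7-2K}.
\]
The function $x\mapsto f_1(u-\log x)/x$ is supported in $[e^{u/2},e^u]$ and has variation $O(e^{-u/2+u/24})$. Its sum over the integers differs from its integral by at most this variation. Since $f$ has integral zero,
\[
(f_1*Z)(u)=\int f_1(y)\,\dd y+O(e^{-u/3})=-\int f_2(y)\,\dd y+O(e^{-u/3})\ll u^{7-2K}.
\]
As $K\geq8$, it follows that $|f*Z|_K\ll1/U$. By \eqref{eq algebra} and \eqref{eq eta}, we then have $|R|_K\ll1/U$. Using \eqref{eq algebra} again, we see that for large $U$ the series defining $L^\sharp$ converges in the norm $|\cdot|_K$, uniformly in $(L,\varphi)$, and that $|L^{\sharp}|_K\ll1/U$. Finally, for $\sigma>1$ we have $\widehat{R}=\widehat{f}/\widehat{M}$ and $\widehat{L^{\sharp}}=\log(1-\widehat{R})$, which gives \eqref{eq Lsharp}.
\end{proof}

Nothing so far has involved $Q$. We fix $U$ at this point and define the second component by
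\begin{equation}\label{eq phisharp}
\varphi^{\sharp}(u)=\frac{1}{2\pi i}\int_{1-i\infty}^{1+i\infty}\chi(s)A(1-s)e^{(s-1)u}\,\dd s.
\end{equation}

\begin{claim}\label{claim phi}
If $Q$ is large enough, then $\|(L^{\sharp},\varphi^{\sharp})\|_X\leq1/4$ for all $(L,\varphi)$ in the closed unit ball of $X$, and
\begin{equation}\label{eq transform phi}
\widehat{\varphi^{\sharp}}(s)=\chi(s)A(1-s),\qquad|\sigma-1|<\kappa.
\end{equation}
\end{claim}
\begin{proof}
Let $Q\geq1$ and $|\sigma-1|\leq\kappa$. Then $d(\sigma-1/2)\geq30\cdot0.49=14.7$, so \eqref{eq chi} and \eqref{eq A} give
\[
\chi(s)A(1-s)\ll_UQ^{-0.98}(1+|t|)^{-2.2}.
\]
We may therefore differentiate \eqref{eq phisharp} once under the integral sign. We may also move the line of integration to $\sigma=1-\kappa$ when $u\geq0$, and to $\sigma=1+\kappa$ when $u<0$. It follows that $\varphi^\sharp\in C^1(\R)$ and
\[
|\varphi^{\sharp}(u)|+|(\varphi^{\sharp})'(u)|\ll_UQ^{-0.98}e^{-\kappa|u|}.
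\]
Together with Claim \ref{claim L}, this proves the norm bound. Fourier inversion gives \eqref{eq transform phi}.
\end{proof}

Let $Q$ be as in Claim \ref{claim phi}. Our map is holomorphic and sends a ball well inside itself, so no separate Lipschitz estimates are needed. This is the principle behind the Earle-Hamilton theorem \cite{EH}; we give the short direct argument.

\begin{claim}\label{claim fixed}
There is a real-valued pair $(L,\varphi)$ in the unit ball of $X$ with $L^{\sharp}=L$ and $\varphi^{\sharp}=\varphi$.
\end{claim}
\begin{proof}
Let $(L,\varphi)=\xi+z\xi'$, where $\xi,\xi'\in X$ and $z$ ranges over an open disc on which this pair stays in the unit ball. We first check that $L^{\sharp}(u)$, $\varphi^{\sharp}(u)$, and $(\varphi^{\sharp})'(u)$ are holomorphic in $z$ for each $u$.

The numbers $\varepsilon_p$ and the measure $P$ are affine functions of $z$. The atoms of $\eta^{\pm}$ are polynomials in the $\varepsilon_p$, and the tails of $\eta^\pm$ are uniformly small by \eqref{eq eta}. Thus $\eta^{\pm}$ and $\exp^*(\pm P)$ are holomorphic in $z$ with respect to the total variation norm, and so is the restriction of $M$ to any bounded interval. By \eqref{eq moments}, the restriction of $g$ to a bounded interval is holomorphic with respect to the supremum norm. The integral defining $c$ and the series defining $D(s)$ converge uniformly in $z$, so $c$ and $A(s)$ are holomorphic in $z$. On bounded intervals, the functions $f$, $R$, and $L^{\sharp}$ arise from these objects through bounded multilinear operations and a uniformly convergent series. Finally, the integrals for $\varphi^{\sharp}$ and $(\varphi^{\sharp})'$ have majorants that are independent of $z$. This proves the asserted holomorphy.

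Now suppose that $\|\xi\|_X\leq1/4$ and $\|\xi'\|_X=1$. By Claim \ref{claim phi}, the functions
\[
(1+|u|)^KL^{\sharp}(u),\qquad e^{\kappa|u|}\varphi^{\sharp}(u),\qquad e^{\kappa|u|}(\varphi^{\sharp})'(u)
\]
are bounded by $1/4$ on the disc $|z|<3/4$. By Cauchy's estimate, their derivatives at $z=0$ have modulus at most $1/3$. Integrating along segments, we conclude that our map is Lipschitz with constant $1/3$ on the closed ball of radius $1/4$, which it sends into itself. The iterates of $(0,0)$ therefore converge to a fixed point. If $(L,\varphi)$ is real-valued, then so is $(L^\sharp,\varphi^\sharp)$, because in that case $A(\bar s)=\overline{A(s)}$, while $\chi(\bar{s})=\overline{\chi(s)}$. Hence the fixed point is real-valued.
\end{proof}

In the second part of the proof we verify that the Euler product $F$ attached to this fixed point has the required properties. The numbers $a(p)=-1+\varepsilon_p$ are real, and they satisfy \eqref{eq ap} by \eqref{eq epsilon} and the choice of $K$. Writing $a(p)=2\cos\theta_p$, we have $b(p^k)=2\cos(k\theta_p)/k$, and $|a(n)|$ is at most the number of divisors of $n$. Thus the Dirichlet series of $F$ converges absolutely for $\sigma>1$, and (S.3) and (S.4) hold.

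Combining \eqref{eq factorization}, \eqref{eq Lsharp}, \eqref{eq identity}, and \eqref{eq transform phi}, we obtain for $1<\sigma<1+\kappa$
\[
F(s)=\widehat{M}(s)-\widehat{f}(s)=A(s)+\widehat{\varphi}(s)=A(s)+\chi(s)A(1-s).
\]
The last expression is holomorphic on the strip $-\kappa<\sigma<1+\kappa$. So $\Xi=\gamma F$ continues holomorphically to $\sigma>-\kappa$, and on that strip
\[
\Xi(s)=\gamma(s)A(s)+\omega\,\gamma(1-s)A(1-s)=\omega\,\Xi(1-s).
\]
This identity extends $\Xi$ to an entire function. Since $1/\gamma$ is entire, so is $F$, and \eqref{eq FE} holds. As $\Xi$ is real on the real axis, \eqref{eq FE} is the same as (S.2). By \eqref{eq chi} and \eqref{eq A}, the function $F$ has polynomial growth in the half-plane $\sigma\geq1/2$. Stirling's formula and the functional equation then show that $\Xi$ has order at most one. The same is true of $1/\gamma$, and hence of $F$. Thus (S.1) holds with $m=0$, and $F\in\Sel$.

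It remains to locate the zeros on $\sigma=1$. By \eqref{eq epsilon}, $\sum_p|\varepsilon_p|/p<\infty$. Moreover, $\widehat{\eta^+}\,\widehat{\eta^-}=1$ for $\sigma\geq3/5$. The right-hand side of \eqref{eq zetaF} is therefore continuous and zero-free on the closed half-plane $\sigma\geq1$. The only singularity of $\zeta$ is its simple pole at $s=1$. Hence $F$ has a simple zero at $s=1$ and vanishes nowhere else on $\sigma=1$. Theorem \ref{th main} is proved. \qed

\section{Concluding remarks}\label{section remarks}

The first two remarks concern the sharpness of \eqref{eq ap}, and the third concerns the scope of Theorem \ref{th main}.

\begin{remark}\label{rm one-sided}
The inequality $a(p)<-1$ must hold for infinitely many primes in Theorem \ref{th main}. More generally, \emph{if $F\in\Sel$ and $\Re e\: a(p)\geq-1$ for all $p>p_0$, then $F$ does not vanish at $s=1$.} This follows from a variant of Ingham's argument \cite{Ingham}.

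Suppose that $F(1)=0$. Then $G(s)=\zeta(s)^2F(s)\overline{F(\bar s)}$ is an entire member of $\Sel$ of degree $d_G\geq2$. For fixed $k$, the coefficient $b(p^k)$ is a polynomial in $a(p),\dots,a(p^k)$, so it is $O_{k,\varepsilon}(p^{\varepsilon})$. Using this for small $k$ and (S.4) for large $k$, we can write
\[
\log G(s)=\sum_{p>p_0}\frac{2+2\,\Re e\: a(p)}{p^{s}}+E(s),
\]
where the Dirichlet series $E$ converges absolutely for $\sigma>1/2$. The function $Ge^{-E}$ is holomorphic for $\sigma>1/2$ and has non-negative Dirichlet coefficients. By Landau's theorem, its series converges there. Hence the series of $G$ converges absolutely for $\sigma>1/2$. This is impossible, because a member of $\Sel$ of degree $d_G>0$ has abscissa of absolute convergence at least $(d_G+1)/(2d_G)$; see \cite{KP6}.
\end{remark}

\begin{remark}\label{rm power}
Suppose that an entire function \eqref{eq Euler} with $a(p)\in[-2,2]$ satisfies $a(p)=-1+O(p^{-\delta})$ for some $0<\delta\leq1/2$. Then the Euler product of $\zeta F$ converges absolutely for $\sigma>1-\delta$, and so $\zeta$ has no zeros in that half-plane. A power saving in \eqref{eq ap} would thus entail a zero-free strip for $\zeta$. The logarithmic weights of Section \ref{section short} allow us to do without any information of that kind.
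\end{remark}

\begin{remark}\label{rm scope}
Every statement that implies non-vanishing on $\Re e\: s=1$ throughout $\Sel$, such as the Riemann hypothesis or the orthonormality conjecture for the full class, is also incompatible with Theorem \ref{th main}. This has no bearing on the corresponding conjectures for automorphic $L$-functions. It shows rather that the axioms (S.1)--(S.4) admit functions of a different nature. We have not tried to optimize the bound $d\geq30$. Our result does not decide whether boundary zeros occur in degree two, nor whether a single member of $\Sel$ can have infinitely many of them.
\end{remark}

\end{document}
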